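\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cc}{\mathrm{c.c.}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[An isolated singularity that absorbs energy]{An isolated singularity of the 2D Euler equation that absorbs energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A planar velocity field of degree $-1/3$ has the right scaling to carry a constant flux of energy into the origin, but a stationary flow never does so. We show that a time-dependent flow can, with an arbitrarily small loss in the degree. For every $M$ and every $\alpha_0>4/3$ we construct a compactly supported, time quasi-periodic solution of the Euler equation with a $C^M$ force. It is locally Lipschitz away from the origin, its vorticity is $O(|x|^{-\alpha})$ with $\alpha<\alpha_0$, and it loses energy at the origin at a constant positive rate. Thus anomalous dissipation at a single point occurs for renormalized solutions with vorticity in $L^p$, for any given $p<3/2$. The exponents $4/3$ and $3/2$ are sharp. The flow consists of nested vortex patches, and energy is handed inward by a chain of four-wave resonances on their boundaries.
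\end{abstract}

\maketitle

\section{Introduction}

We consider an ideal incompressible fluid in the plane, governed by
\begin{equation}\label{euler}
\p_t\bu+\bu\cdot\n\bu+\n p=\ff,\qquad \n\cdot\bu=0 .
\end{equation}
Luo and Shvydkoy \cite{LS,LS2} classified the unforced stationary solutions with a homogeneous stream function $r^\lambda\psi(\theta)$. One of their motives was the case $\lambda=2/3$. A velocity of size $r^{-1/3}$ lies locally in the Onsager-critical space $B^{1/3}_{3,\infty}$, and by its scaling it could carry the same energy flux through every circle around the origin. This would realize Onsager's cascade in its simplest geometry: a regular force does work on a regular flow, and the energy disappears at one point. They found that the flux vanishes for all homogeneous solutions; see also \cite{Sh10}, and \cite{Sh18} for three dimensions. This leaves open whether an isolated singularity of an ideal flow can absorb energy at all.

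The non-conservative solutions in the literature are of a different kind. Those obtained by convex integration \cite{Is,GR,NV} reach every regularity below $1/3$, and the constructions oscillate at all scales throughout open sets. In the forced examples of \cite{BD,CP} a passive component is mixed up to one singular time, at which the force loses its smoothness. We refer to \cite{Dr} for a survey. In the plane it is natural to measure regularity by the vorticity $\omega$. Energy is conserved if $\omega\in L^\infty_tL^{3/2}_x$ \cite{CCFS,CLNS}, and Huysmans \cite{Hu} recently showed that $\omega\in L^{3/2}_{t,x}$ implies both conservation and renormalization. In the opposite direction, Bru\`e, Colombo and Kumar \cite{BCK} constructed non-conservative unforced solutions with $\omega\in C_tL^p$ for $p\le1+1/6500$, and conjectured that $3/2$ is sharp.

In this paper we show that a point can absorb energy, at every exponent beyond the critical one.

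\begin{theorem}\label{t:main}
Let $M\geq1$ be an integer and let $\alpha_0>4/3$. There are $\alpha\in(4/3,\alpha_0)$, a constant $\Pi>0$, and a distributional solution $(\bu,p,\ff)$ of \eqref{euler} on $\R^2\times\R$, supported in a fixed disc and quasi-periodic in time with two frequencies, with the following properties.
\begin{itemize}
\item[(i)] $\ff\in C^M(\R^2\times\R)$, with bounded derivatives.
\item[(ii)] $\bu$ and $p$ are locally Lipschitz in $\{x\neq0\}\times\R$, and
\[
|\bu|\le C|x|^{1-\alpha},\qquad |\n\bu|\le C|x|^{-\alpha},\qquad |p|\le C|x|^{2-2\alpha}.
\]
\item[(iii)] In the sense of distributions on $\R^2\times\R$,
\begin{equation}\label{balance}
\p_t\frac{|\bu|^2}2+\n\cdot\Big[\Big(\frac{|\bu|^2}2+p\Big)\bu\Big]=\ff\cdot\bu-\Pi\,\delta_{x=0}.
\end{equation}
\end{itemize}
\end{theorem}

By (ii), $\omega\in L^\infty_tL^p_x$ for all $p<2/\alpha$, and $\bu\in L^\infty_tB^{5/3-\alpha}_{3,\infty}$. These exponents approach $3/2$ and $1/3$ as $\alpha\to4/3$. Away from the origin the vorticity is carried by a Lipschitz flow, and it is a renormalized solution of its transport equation in the whole plane. By (iii) the local energy inequality holds, and the mean work of the force equals $\Pi$. To our knowledge this is the first solution with a nonzero energy flux into an isolated singularity. Two hypotheses cannot be improved: the bounds (ii) with $\alpha<4/3$ force $\Pi=0$, and no stationary example exists (Proposition~\ref{p:stat}). We do not reach $\alpha=4/3$, and our force has an arbitrary but finite number of derivatives.

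Let us describe the flow. We replace the rotational homogeneous solution $r^{2-\alpha}$ by a staircase of concentric patches with radii $q^n$, where the $n$th boundary turns with angular velocity $N^n$. Each boundary carries a Kelvin wave with the same angular wavenumber $m$ and with frequency proportional to $N^n$. We take $N$ to be the golden ratio, because then
\begin{equation}\label{golden}
2N^n=N^{n-2}+N^{n+1}.
\end{equation}
So the waves $n-2$, $n$, $n+1$ are in exact four-wave resonance. The resulting amplitude equations have a solution that transports energy inward at a constant rate and transports no angular momentum. For $\alpha>4/3$ its relative amplitudes decay geometrically in $n$. The expansion in the amplitude can then be continued to any finite order, and what remains is absorbed in a $C^M$ force.

Several ingredients are borrowed. Constant-flux states of resonant waves are the subject of wave turbulence \cite{ZLF}. The amplitude equations resemble the dyadic model with its dissipative fixed point \cite{CFP}, and golden-ratio spacing is familiar from logarithmic lattices \cite{CaM}. The area variable for a patch boundary is the one used for quasi-periodic patches in \cite{BHM}. Placing the error of a multiscale ansatz in a regular force follows C\'ordoba and Mart\'inez-Zoroa \cite{CM}. The proof below is self-contained.

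In Section~\ref{s:general} we dispose of the stationary case, and then derive the contour equations, their conservation laws and their linear theory. Section~\ref{s:cascade} constructs the cascade. In Section~\ref{s:proof} we complete the proof of Theorem~\ref{t:main} and comment on its relation to Onsager's conjecture.

\section{General considerations and the stationary case}\label{s:general}

\subsection{Stationary flows}
We write $H=p+|\bu|^2/2$ for the Bernoulli function. The vanishing of the flux for homogeneous solutions with a point singularity has an elementary explanation that does not use homogeneity.

\begin{proposition}\label{p:stat}
Let $(\bu,p)$ be a stationary solution of \eqref{euler} that is locally Lipschitz in $\{0<|x|<1\}$, with $\bu,\ff\in L^2(\{|x|<1\})$. Then for $0<r<1$,
\[
\oint_{|x|=r}Hu_r\,ds=\int_{|x|<r}\ff\cdot\bu\,dx .
\]
\end{proposition}
\begin{proof}
Let $H_L$ be $H$ truncated at $\pm L$. Since $\bu\cdot\n H=\ff\cdot\bu$, we have $\n\cdot(H_L\bu)=\mathbf 1_{|H|<L}\,\ff\cdot\bu$ a.e. As $\bu\in L^2$, there are $r_j\to0$ with $\oint_{|x|=r_j}|\bu|\,ds\to0$. Integrate over $r_j<|x|<r$, let $j\to\infty$, and then let $L\to\infty$.
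\end{proof}

\subsection{Parameters and function spaces}
Let $N=(1+\sqrt5)/2$. Fix a nondegenerate compact interval $I\subset(4/3,\min\{\alpha_0,3/2\})$. For $\alpha\in I$ put
\[
q=N^{-1/\alpha},\qquad \gamma=(Nq^2)^2,\qquad \rho=(N\gamma)^{-1/4}.
\]
Then $N^{-1/2}<Nq^2<1$ and $N^{-1/12}<\rho<1$. Fix $K$ such that $\rho^K\le N^{-M-4}$ on $I$, and let $s_0=3K+M+4$. Next we choose a large integer $m$, depending on $I$ and $K$, and set
\[
\tau=q^m .
\]
After that we choose $\alpha\in I$ outside a null set, and finally a small amplitude $\e>0$. Constants never depend on $\e$ or on the index of a contour. In estimates that display $m$ or $\tau$, they are also independent of $m$ and of $\alpha\in I$.

Frequencies will belong to the ring $\Z[N]$. Let $\mu'$ be the algebraic conjugate of $\mu\in\Z[N]$, so that $N'=-1/N$ and $|\mu\mu'|\ge1$ for $\mu\ne0$. Put
\[
\langle\mu\rangle_n=1+N^{-n}|\mu|+N^n|\mu'|=\langle N^{-n}\mu\rangle_0 .
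\]
With a number $\nu>0$ to be fixed in Lemma~\ref{l:eig}, we consider functions
\[
g=\sum_{\kappa\in\Z,\ \mu\in\Z[N]}\hat g(\kappa,\mu)\,e^{i(\kappa m\theta-\mu\nu t)},\qquad
\|g\|_{n,s}=\sum|\hat g(\kappa,\mu)|\,e^{m|\kappa|}\langle\mu\rangle_n^s .
\]
Let $\|g\|'_{n,s}$ be the same norm with $e^{m|\kappa|/2}$ in place of $e^{m|\kappa|}$. Both are algebra norms, and
\begin{equation}\label{norms}
\|g\|_{n,s}\le N^{s|n-n'|}\|g\|_{n',s},\qquad \|\p_tg\|_{n,s-1}\le\nu N^n\|g\|_{n,s}.
\end{equation}
We denote by $P_k$ the projection on the angular mode $e^{ik\theta}$, and by $(g,h)$ the mean of $gh$ over $\theta$ and $t$. Let $X^s_j$ be the space of sequences $(g_n)_{n\in\Z}$ of real functions with spectrum in $1\le|\kappa|\le j$ and with
\[
\sup_n\rho^{-j|n|}\|g_n\|_{n,s}<\infty .
\]

\subsection{Nested patches}
Let $b=(b_n)_{n\in\Z}$ be a small real sequence. Let $\bar\psi(r)$ be the stream function of the radial flow whose angular velocity at $r=q^n$ is $N^n(1+b_n)$ and whose vorticity is constant between consecutive circles. Then $r\bar\psi'$ is piecewise linear in $r^2$. The vorticity in $q^{n+1}<r<q^n$ is $N^nw_n$, and it jumps by $2N^n\beta_n$ on entering the disc $\{r<q^n\}$, where
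\[
w_n=\frac{2\big(1+b_n-Nq^2(1+b_{n+1})\big)}{1-q^2},\qquad \beta_n=\frac12\Big(w_n-\frac{w_{n-1}}N\Big).
\]
For $b=0$ we write $w$ and $\beta$. Note that $0<w<2$, that $\beta=(1-N^{-1})w/2>0$, and that $\beta$ is a strictly monotone function of $\alpha$.

We deform the discs into the domains
\[
D_n(t)=\{r^2<q^{2n}(1+2\xi_n(\theta,t))\},
\]
where $\xi_n$ is real, has zero mean in $\theta$, and $\|\xi_n\|_{n,s}\le1/20$. The areas are unchanged and the domains are nested. Let $\psi$ be $\bar\psi$ plus the sum over $n$ of the Newtonian potentials of $2N^n\beta_n(\mathbf 1_{D_n}-\mathbf 1_{\{r<q^n\}})$. Stream functions are understood modulo functions of $t$.

Inside $D_n$ the potential of $\mathbf 1_{D_n}$ is $r^2/4$ plus a harmonic function, and outside it is harmonic. We expand these harmonic functions at $0$ and at $\infty$. In terms of
\[
G_\sigma(\xi)=\int_0^\xi(1+2\eta)^{-\sigma/2}d\eta=\xi-\frac\sigma2\xi^2+\dots
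\]
we find that in the layer $D_n\setminus D_{n+1}$
\begin{equation}\label{layer}
\psi=\bar\psi_n(r)-\sum_{n'\in\Z}\beta_{n'}(Nq^2)^{n'}\sum_{k\in m\Z\setminus0}\frac1{|k|}\Big(\frac r{q^{n'}}\Big)^{\sigma}P_kG_\sigma(\xi_{n'}).
\end{equation}
Here $\sigma=|k|$ for $n'\le n$, $\sigma=-|k|$ for $n'>n$, and $\bar\psi_n$ is the analytic continuation of $\bar\psi$ from $q^{n+1}<r<q^n$. Indeed,
\begin{equation}\label{Gbound}
\|(1+2\xi_n)^{\sigma/2}\|_{n,s}+\|G_\sigma(\xi_n)\|_{n,s}\le2e^{|\sigma|/16},
\end{equation}
so the series converges for $e^{-1/2}q^{n+1}\le r\le e^{1/2}q^n$. This region contains the closed layer, and \eqref{layer} holds there by analytic continuation.

Let $(Nq^2)^nF_n$ be the trace of $\psi$ on $\p D_n$, with its $\theta$-mean removed. By \eqref{layer}, $F_n=\sum_{n'}F_{n,n'}$, where, up to the $\theta$-mean,
\begin{equation}\label{F}
\begin{split}
F_{n,n'}={}&\delta_{nn'}\int_0^{\xi_n}\frac{1+b_n+w_n\eta}{1+2\eta}\,d\eta\\
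&-\beta_{n'}(Nq^2)^{n'-n}\sum_{k\in m\Z\setminus0}\frac{q^{|k||n-n'|}}{|k|}(1+2\xi_n)^{\sigma/2}P_kG_\sigma(\xi_{n'}).
\end{split}
\end{equation}
A curve $r=r(\theta,t)$ moves with the field $\n^\perp\psi$ if and only if $\p_t(r^2/2)+\p_\theta[\psi(r(\theta,t),\theta,t)]=0$. So the Euler equation for the patches reads $W_n=0$ for all $n$, where
\begin{equation}\label{W}
W_n=N^{-n}\p_\theta^{-1}\p_t\xi_n+F_n .
\end{equation}

\begin{lemma}\label{l:taylor}
Let $m$ be large and $s\le s_0$. Let $\xi=\sum_{j=1}^K\e^j\xi^{(j)}$ and $b=\sum_{j=2}^K\e^jb^{(j)}$, with $\xi^{(j)}\in X^s_j$ and $b^{(j)}_n=O(\rho^{j|n|})$. Then there are $F^{(j)}\in X_j^s$ such that, for small $\e$,
\[
\Big\|F_n-\sum_{j=1}^K\e^jF^{(j)}_n\Big\|'_{n,s}\le C(\e\rho^{|n|})^{K+1}.
\]
\end{lemma}
\begin{proof}
We have $\|P_kg\|'_{n,s}\le e^{-|k|/2}\|g\|_{n,s}$. By \eqref{norms} and \eqref{Gbound}, $F_{n,n'}$ is therefore holomorphic in $\xi_n$, $\xi_{n'}$ and $b$ on a fixed ball, with
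\begin{equation}\label{Fbound}
\|F_{n,n'}\|'_{n,s}\le C\tau^{|n-n'|/2}.
\end{equation}
It involves $b$ only at the indices $n'-1,n',n'+1$. So it is holomorphic in $\e$ for $|\e|\le c\rho^{-\min(|n|,|n'|)}$. Apply Cauchy's estimates and sum over $n'$, using $\tau^{1/2}\le\rho^{K+1}/2$. The $j$th coefficient has spectrum in $|\kappa|\le j$, and on such functions the two norms are equivalent.
\end{proof}

\subsection{Conservation laws and the flux}
For $D=\p_\theta$ or $D=\p_t$, put
\[
T^D_{n,n'}=\gamma^n\beta_n(F_{n,n'},D\xi_n),\qquad \Pi^D_n=\sum_{n_1>n\ge n_2}T^D_{n_1,n_2},\qquad \Pi_n=\Pi_n^{\p_t}.
\]
By \eqref{Fbound}, $|T^D_{n,n'}|\le C\gamma^n\tau^{|n-n'|/2}\sup|D\xi_n|$, so the sums converge for $s\geq 1$.

\begin{lemma}\label{l:cons}
For both choices of $D$,
\begin{equation}\label{telescope}
\gamma^n\beta_n(W_n,D\xi_n)=\Pi^D_{n-1}-\Pi^D_n .
\end{equation}
Moreover, let $\tilde\psi$ be the double sum in \eqref{layer}, with its sign, so that $\psi=\bar\psi_n+\tilde\psi$. Then the function
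\begin{equation}\label{Pn}
\mathcal P_n(t)=\int_0^{2\pi}\tilde\psi\;r\p_r\p_t\tilde\psi\,d\theta\,\Big|_{r=q^{n+1/2}}
\end{equation}
has mean value $4\pi\Pi_n$.
\end{lemma}
\begin{proof}
Since $(1+2\xi)^{-\sigma/2}D\xi=DG_\sigma(\xi)$, for $n>n'$ we have
\begin{equation}\label{T}
T^D_{n,n'}=-\beta_n\beta_{n'}(Nq^2)^{n+n'}\sum_k\frac{q^{|k|(n-n')}}{|k|}\big(P_kG_{|k|}(\xi_{n'}),DG_{-|k|}(\xi_n)\big).
\end{equation}
The formula for $T^D_{n',n}$ is the same with $D$ on the other factor. Hence $T^D_{n',n}=-T^D_{n,n'}$.

Up to a function of $\xi_n$ and a function of $t$, the term $F_{n,n}$ is a multiple of the trace on $\p D_n$ of the potential of $D_n$. Pairing that trace with $D\xi_n$ gives the derivative of the self-energy of the patch, under rotation or in time. Its mean is zero, so $T^D_{n,n}=0$. Also $(\p_\theta^{-1}\p_t\xi_n,D\xi_n)=0$. This proves \eqref{telescope}.

Split $\tilde\psi=\psi^o+\psi^i$ into the terms with $n'\le n$ and with $n'>n$. Then $r\p_r\tilde\psi=|\p_\theta|(\psi^o-\psi^i)$, so the mean of $\mathcal P_n$ is $-4\pi(|\p_\theta|\psi^o,\p_t\psi^i)$. By \eqref{layer} and \eqref{T} this is $4\pi\Pi_n$.
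\end{proof}

We will see in Section~\ref{s:proof} that $\mathcal P_n$ is the inward flux of energy through the circle $r=q^{n+1/2}$.

\subsection{Linear waves}
Write $W=L\xi+\cN(\xi,b)$, where $L$ is the linearization at $\xi=0$, $b=0$. Let $a^\kappa_n=(Nq^2)^{-n}\tau^{\kappa|n|}$, and let $*$ denote convolution on $\Z$. On the Fourier mode $(\kappa,\mu)$ with $\kappa\ge1$,
\[
(Lx)_n=\frac{(A_\kappa x)_n-\mu\nu x_n}{\kappa mN^n},\qquad (A_\kappa x)_n=N^n\big(\kappa m\,x_n-\beta(a^\kappa*x)_n\big).
\]
The modes with $\kappa<0$ are obtained by complex conjugation.

\begin{lemma}\label{l:eig}
For large $m$ and $1\le\kappa\le K$ there are a real number $\nu_\kappa=\kappa m-\beta+O(\tau)$, analytic in $\alpha$, and a real sequence $v^\kappa$ such that
\[
A_\kappa v^\kappa=\nu_\kappa v^\kappa,\qquad v^\kappa_0=1,\qquad \sum_{n\ne0}(3\tau)^{-|n|}|v^\kappa_n|\le C/m .
\]
We set $\nu=\nu_1$ and $v=v^1$.
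\end{lemma}
\begin{proof}
Dropping the superscript, the eigenvalue equation is
\[
v_n=\frac{\beta\sum_{n'\ne n}a_{n-n'}v_{n'}}{\kappa m-\beta-N^{-n}\nu_\kappa}\quad(n\ne0),\qquad \nu_\kappa=\kappa m-\beta-\beta\sum_{n'\ne0}a_{-n'}v_{n'} .
\]
The norm $\sum(3\tau)^{-|n|}|x_n|$ is submultiplicative under convolution, and $a^\kappa$ has norm $O(1)$. For $|\nu_\kappa-\kappa m|\le2$ the denominators have modulus at least $cm\max(1,N^{-n})$. So the right-hand sides define a contraction. The iteration also converges for complex $\alpha$ near a real one, which gives analyticity.
\end{proof}

The translate $v^\kappa_{\cdot-l}$ is an eigenvector of $A_\kappa$ with eigenvalue $N^l\nu_\kappa$. Put $\tilde v^\kappa_n=N^{-n}v^\kappa_n$ and $\tilde v=\tilde v^1$. On the mode $(\kappa,\mu)$ we obtain
\begin{equation}\label{factor}
L(v^\kappa*y)=\frac1{\kappa m}\,\tilde v^\kappa*\big((\nu_\kappa-N^{-l}\mu\nu)\,y_l\big)_{l\in\Z}.
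\end{equation}
The sequences $v^\kappa$ and $\tilde v^\kappa$ are invertible under convolution by a Neumann series. They and their inverses equal $\delta_{n0}+O(m^{-1}(3N\tau)^{|n|})$. By \eqref{norms}, all four act boundedly on $X_j^s$ for $j\le K$ and $s\le s_0$. The Kelvin waves
\[
v_{n-l}E_l,\qquad E_l=e^{i(m\theta-N^l\nu t)},\qquad l\in\Z,
\]
lie in the kernel of $L$. For typical $\alpha$ they are the only obstruction to inverting it.

\begin{lemma}\label{l:inv}
For large $m$ and almost every $\alpha\in I$ the following holds. If $j\le K$, $3\le s\le s_0$ and $g\in X^s_j$, then
\[
g_n=(L\,L^{-1}g)_n+\sum_l\big(R_l(g)\,\tilde v_{n-l}E_l+\cc\big).
\]
Here $L^{-1}:X^s_j\to X_j^{s-3}$ is a bounded operator with real coefficients on each Fourier mode, and $R_l(g)=\big(\tilde v^{-1}*\hat g(1,N^l)\big)_l=O(\rho^{j|l|})$.
\end{lemma}
\begin{proof}
We invert \eqref{factor}, omitting the entries with $\kappa=1$ and $\mu=N^l$. It suffices to show that the other divisors satisfy
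\[
|\nu_\kappa-N^{-l}\mu\nu|\ge c\langle\mu\rangle_l^{-3}.
\]
Since $N$ is a unit, we may take $l=0$. For $\kappa=1$ and $\mu\ne1$ we have $|\mu-1|\ge|\mu'-1|^{-1}\ge\langle\mu\rangle_0^{-1}$.

Let $\kappa\ge2$. There are $O(R^2)$ elements $\mu$ with $\langle\mu\rangle_0\le R$. By the Borel--Cantelli lemma, almost every real $y$ satisfies $|y-\mu|\ge c(y)\langle\mu\rangle_0^{-3}$ for all $\mu$. As $m\to\infty$ we have $m(\nu_\kappa/\nu-\kappa)\to(\kappa-1)\beta$, which takes different values at the two ends of $I$. So for large $m$ the ratio $\nu_\kappa/\nu$ is a non-constant analytic function of $\alpha$, and the preimage of a null set under it is null.
\end{proof}

Lemmas~\ref{l:taylor} and~\ref{l:inv} remain true, with the same proofs, if the weight $\rho$ is replaced by $1/N$. We will use this once.

\section{Construction of the cascade}\label{s:cascade}

We now solve the contour equations to order $K$ at all small scales, with a nonzero flux.

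\begin{proposition}\label{p:cascade}
Let $m$ be large. For almost every $\alpha\in I$ and all small $\e$ there are $\xi$ and $b$ as in Lemma~\ref{l:taylor}, with $s=M+4$, such that
\begin{itemize}
\item[(i)] $\|W_n\|'_{n,M+3}\le C\rho^{Kn}$ for $n\ge0$;
\item[(ii)] the limit $\Pi_\infty=\lim_{n\to+\infty}\Pi_n$ exists and is positive.
\end{itemize}
\end{proposition}

The proof occupies the rest of this section.

\subsection{Reduction to the amplitudes}
Let $z=\sum_{j=1}^K\e^jz^{(j)}$ and $b=\sum_{j=2}^K\e^jb^{(j)}$ be given, where $z^{(j)}$ is a complex sequence, $b^{(j)}$ is a real one, and both are $O(\rho^{j|l|})$. We define $\xi=\sum_{j=1}^K\e^j\xi^{(j)}$ by requiring that
\begin{equation}\label{recursion}
\xi_n=\sum_l(z_lv_{n-l}E_l+\cc)-\big(L^{-1}\cN(\xi,b)\big)_n\quad\bmod\e^{K+1}.
\end{equation}
The coefficient of $\e^j$ in $\cN$ involves only $\xi^{(1)},\dots,\xi^{(j-1)}$. So Lemmas~\ref{l:taylor} and~\ref{l:inv} determine $\xi^{(j)}\in X_j^{s_0-3(j-1)}$ by induction. They also give
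\begin{equation}\label{residual}
W_n=\sum_l(R_l\tilde v_{n-l}E_l+\cc)+O\big((\e\rho^{|n|})^{K+1}\big)
\end{equation}
in the norm $\|\cdot\|'_{n,M+3}$. Here $R_l=\sum_{j\le K}\e^jR^{(j)}_l$ is the Taylor polynomial of $R_l(\cN(\xi,b))$, and $R_l^{(j)}=O(\rho^{j|l|})$.

Give $z$ degree one and $b$ degree two. Terms quadratic in $z$ have even $\kappa$, so they do not contribute to $R_l$. Hence
\begin{equation}\label{R}
R_l=z_l(Bb)_l+C_l(z)+\text{terms of degree}\ge4,
\end{equation}
where $C_l$ is cubic. From \eqref{F},
\[
(Bb)_l=\sum_n(\tilde v^{-1})_{l-n}\Big[b_nv_{n-l}-\frac1m\sum_{n'}(\beta_{n'}-\beta)\,a^1_{n-n'}v_{n'-l}\Big].
\]
So $B$ is real, and $B=\mathrm{Id}+O(1/m)$ on sequences of size $O(\rho^{j|l|})$, $j\le K$. In particular $B$ is invertible there.

\subsection{The cubic terms}
A monomial $z_{l_1}z_{l_2}\bar z_{l_3}$ can occur in $C_l$ only if $N^{l_1}+N^{l_2}=N^{l_3}+N^l$. The nontrivial solutions of this equation are exactly those in \eqref{golden}. Indeed, suppose the two sides have no common term, and normalize the largest term to be $1$. Since $N^{-1}+N^{-2}=1$, the other side must be $2N^{-1}$, and the remaining term is $2N^{-1}-1=N^{-3}$.

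All our operators have real coefficients and commute with the shift of the index, accompanied by $t\mapsto Nt$. Therefore
\[
C_l=z_l\sum_{l'}c_{l'}|z_{l+l'}|^2+c\,\bar z_lz_{l-2}z_{l+1}+c'z_{l+2}^2\bar z_{l+3}+c''z_{l-1}^2\bar z_{l-3},
\]
with real coefficients independent of $l$.

\begin{lemma}\label{l:manley}
Let $J_l=\frac c2\gamma^l\im(\bar z_l^2z_{l-2}z_{l+1})$. Then
\begin{equation}\label{manley}
\gamma^l\im(\bar z_lC_l)=2J_l-J_{l-1}-J_{l+2}.
\end{equation}
\end{lemma}
\begin{proof}
Put $d=\sum_n(\gamma/N)^nv_n^2>0$. The waves $E_l$ are orthogonal, so \eqref{residual} and \eqref{R} give, modulo $\e^5$,
\begin{equation}\label{pair}
\begin{split}
\sum_n\gamma^n\beta_n(W_n,\p_t\xi_n)&=-2\nu\beta d\sum_lN^l\gamma^l\im(\bar z_lC_l),\\
\sum_n\gamma^n\beta_n(W_n,\p_\theta\xi_n)&=2m\beta d\sum_l\gamma^l\im(\bar z_lC_l),
\end{split}
\end{equation}
whenever the series converge uniformly in $\e$ at this order.

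Take $b=0$ and $z=\e z^{(1)}$ supported in $\{0,2,3\}$, and solve \eqref{recursion} with the weight $1/N$ in place of $\rho$. Since $N^{-1}<\gamma<1$ and $N\gamma<N^{1/3}$, the series converge, and
\[
|\Pi^D_n|\le C\gamma^n(1+N^n)N^{-|n|}\to0\quad\text{as }n\to\pm\infty .
\]
By \eqref{telescope}, both sums in \eqref{pair} vanish. For $l=0,2,3$ the quantity $\im(\bar z_lC_l)$ is $\im(\bar z_2^2z_0z_3)$ times $-c'$, $c$ and $-c''$, respectively. Hence
\[
c'+\gamma^3c''=\gamma^2c,\qquad c'+N^3\gamma^3c''=N^2\gamma^2c .
\]
By \eqref{golden} the solution is $c'=\gamma^3c''=\gamma^2c/2$, which gives \eqref{manley}.
\end{proof}

\subsection{The resonance is active}
We must show that the coefficient $c$ does not vanish. This is where we use the fact that the wave counted twice in \eqref{golden} lies between the other two.

\begin{lemma}\label{l:c}
Let $g=w/2-1-\beta/2$, which is negative. Then $c=-8g\beta q^{-2}\tau^3(1+O(1/m))$. In particular, $c>0$ for large $m$.
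\end{lemma}
\begin{proof}
The number $c$ is the coefficient of $\bar z_0z_{-2}z_1$ in $R_0$. The pairs $\bar z_0z_{-2}$ and $\bar z_0z_1$ have $\kappa=0$. So the only second order wave that matters is $z_{-2}z_1$, with $(\kappa,\mu)=(2,2)$. Its divisors $\nu_2-2N^{-l}\nu$ equal $\beta+O(\tau)$ for $l=0$ and have modulus at least a fixed multiple of $m$ for $l\neq0$.

\emph{Step 1: only the contour $0$ acts nonlinearly.} Unwinding \eqref{recursion} and \eqref{F}, we write $c$ as a sum over trees whose vertices are placed at contours. A tree has four endpoints: the waves originate at $-2$, $0$ and $1$, and $R_0$ is read at $0$. The branching vertices are the contours at which factors are multiplied. The edges are the kernels $v$, $a^\kappa$, $L^{-1}$ and $\tilde v^{-1}$, and an edge from $n$ to $n'$ contributes $O(m^C(C\tau)^{|n-n'|})$.

Every tree joins $-2$ to $1$, so its total length is at least $3$. The trees of length at least $4$ contribute $O(m^C\tau^4)$ in all. Suppose a tree branches at $n>0$. At most one endpoint lies in $[n,\infty)$, so two branches cross the interval $(n-1,n)$, and the length is at least $4$. The same holds for $n<0$, and for any tree in which a path leaves the contour $0$ and returns to it.

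Thus, modulo $O(m^C\tau^4)$, the other contours act on $\p D_0$ only through the linear fields of the outer wave $z_{-2}$ and the inner wave $z_1$. By Lemma~\ref{l:eig} these fields have amplitudes
\begin{align*}
h_-&=\frac\beta m\sum_{n'<0}a^1_{-n'}v_{n'+2}=\frac{\beta\tau^2}{m(Nq^2)^2}\,(1+O(1/m)),\\
h_+&=\frac\beta m\sum_{n'>0}a^1_{-n'}v_{n'-1}=\frac{\beta Nq^2\tau}m\,(1+O(1/m)).
\end{align*}

\emph{Step 2: the computation on one contour.} We write $\xi=\xi_0$ and drop $\theta$-means. The first term in \eqref{F} is $\xi+(w/2-1)\xi^2+\dots$, and the sum over $k$ for $n'=n=0$ is $|\p_\theta|^{-1}\xi+\xi^2/2+\dots$. So the relevant part of $F_0$ is
\[
(1-\beta|\p_\theta|^{-1})\xi+g\xi^2+Q(\xi)-(1+2\xi)^{m/2}h_-z_{-2}E_{-2}-(1+2\xi)^{-m/2}h_+z_1E_1,
\]
where $Q$ is cubic with coefficients $O(m)$.

Let $x_-$, $x_+$ and $y$ be the coefficients in $\xi$ of $z_{-2}E_{-2}$, $z_1E_1$ and $z_{-2}z_1E_0^2$. The symbol of the linear part of $W_0$ is $1-(\beta+\mu\nu)/(\kappa m)$, and $\nu=m-\beta+O(\tau)$. Since $1-N^{-2}=N^{-1}$ and $1-N=-N^{-1}$, the first order equations give
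\[
x_-=Nh_-(1+O(1/m)),\qquad x_+=-Nh_+(1+O(1/m)).
\]
At $(\kappa,\mu)=(2,2)$ the symbol is $(\beta+O(\tau))/(2m)$. The second order equation is
\[
\frac{\beta+O(\tau)}{2m}\,y=-2gx_-x_++m(x_+h_--x_-h_+)=-2Nm\,h_-h_+(1+O(1/m)).
\]
Finally, up to a factor $1+O(1/m)$, the coefficient of $\bar z_0z_{-2}z_1$ is
\[
2gy+O(m)x_-x_+-m(m-2)x_+h_--m(m+2)x_-h_+ .
\]
Since $x_+h_-+x_-h_+=O(h_-h_+/m)$, all terms but the first are $O(mh_-h_+)$. Hence
\[
c=-\frac{8gN}\beta\,m^2h_-h_+(1+O(1/m))+O(m^C\tau^4),
\]
which is the claim.
\end{proof}

\subsection{Choice of the phases}
We take $z_l=0$ for $l<0$, and for $l\ge0$
\[
z_l=\e\rho^le^{i\vartheta_l}\ \bmod\e^{K+1},\qquad \vartheta_l=-\frac{\pi l}4+\sum_{j=1}^{K-3}\e^j\vartheta^{(j)}_l,\qquad \vartheta_l^{(j)}=O(\rho^{jl}).
\]
We claim that the real sequences $\vartheta^{(j)}$ and $b^{(j)}$ can be chosen so that
\begin{equation}\label{solved}
R_l=0\quad\text{for all }l\ge3 .
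\end{equation}

Put $\Phi_l=\vartheta_{l-2}+\vartheta_{l+1}-2\vartheta_l$ and $S_l=\sin\Phi_l$. Since $\gamma\rho^4=1/N$, we have
\begin{equation}\label{J}
J_l=\frac{c\e^4}{2\rho}N^{-l}S_l\quad(l\ge2),\qquad J_l=0\quad(l<2).
\end{equation}
For $l\ge3$ consider $Y_l=R_l/z_l$, a power series in $\e$ whose $j$th coefficient is $O(\rho^{jl})$. We need it to vanish through order $K-1$. By \eqref{R} and \eqref{manley},
\begin{align}
\im Y_l&=\frac{c\e^2\rho^{2l}}{2\rho}\big(2S_l-NS_{l-1}-N^{-2}S_{l+2}\big)+\dots,\label{imY}\\
\re Y_l&=(Bb)_l+\re(C_l/z_l)+\dots\label{reY}
\end{align}
The dots come from the terms of degree at least four in \eqref{R}. They start at order $\e^3$, and at order $\e^{j+2}$ they involve only $\vartheta^{(j')}$ and $b^{(j'+2)}$ with $j'<j$.

At leading order $\Phi_l=\pi/4$ for all $l$, so the bracket in \eqref{imY} vanishes by \eqref{golden}. At order $\e^{j+2}$ with $j\ge1$, and because $c\cos(\pi/4)\ne0$, the equation $\im Y_l=0$ asks us to solve
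\[
2\Phi^{(j)}_l-N\Phi^{(j)}_{l-1}-N^{-2}\Phi^{(j)}_{l+2}=y_l,\qquad \vartheta^{(j)}_{l-2}+\vartheta^{(j)}_{l+1}-2\vartheta^{(j)}_l=\Phi_l^{(j)},
\]
with a known right-hand side $y_l=O(\rho^{jl})$. A recurrence with constant coefficients is solvable in sequences of size $O(\varrho^l)$ as long as no characteristic root has modulus $\varrho$. Here the roots are $1,N,-N^2$ and $1,N,-1/N$. So it suffices to discard the finitely many $\alpha$ for which $\rho^j=1/N$ with some $j\le K$.

Once $\vartheta^{(j)}$ is known, we solve $\re Y_l=0$ at order $\e^{j+2}$ by inverting $B$, extending the data by zero to $l<3$. This gives $b^{(j+2)}_l=O(\rho^{(j+2)|l|})$. Induction on $j=0,\dots,K-3$ proves \eqref{solved}.

\subsection{The residual and the flux}
By \eqref{solved}, only $l\le2$ remains in \eqref{residual}. The terms $\tilde v_{n-l}E_l$ have norm at most $C(C\tau)^{|n-l|}$ at level $n$. For large $m$ we conclude that
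\[
W_n=\e^3\sum_{l\le2}\big(R^{(3)}_l\tilde v_{n-l}E_l+\cc\big)+O\big(\e^4\min\{1,\rho^{Kn}\}\big),
\]
and that the sum is $O(\min\{1,\rho^{Kn}\})$. This proves part (i) of the proposition.

Next, $\gamma^n|\p_t\xi_n|\le C\e\rho^{-4n}$. Hence $\Pi_n\to0$ as $n\to-\infty$. Since $K>4$, the series $\sum_n\gamma^n\beta_n(W_n,\p_t\xi_n)$ converges, and the first identity in \eqref{pair} holds with an error $O(\e^5)$. By \eqref{telescope}, the limit $\Pi_\infty$ exists and equals minus this series. Using \eqref{manley} and \eqref{J},
\begin{align*}
\Pi_\infty&=2\nu\beta d\,\big(-J_2-NJ_3+N^2(2J_2-J_4)\big)+O(\e^5)\\
&=\frac{\nu\beta dc}{\sqrt2\,\rho}\,(2-3N^{-2})\,\e^4+O(\e^5).
\end{align*}
This is positive for small $\e$, by Lemma~\ref{l:c}. Proposition~\ref{p:cascade} is proved.

\section{Proof of the theorem and further discussion}\label{s:proof}

\subsection{From the contours to the Euler equation}
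Fix $\xi$ and $b$ from Proposition~\ref{p:cascade}. By \eqref{layer}, in the layer $D_n\setminus D_{n+1}$ with $n\ge-1$,
\begin{equation}\label{psibound}
|\n^a\p_t^{a'}\psi|\le C_a(Nq^2)^nq^{-an}N^{a'n},\qquad a\ge1,\quad a'\le M+2 .
\end{equation}

The contours do not move exactly with $\n^\perp\psi$. We correct this by a stream function that is harmonic near each contour, so that the force does not see the jumps of vorticity. The map
\[
\theta\mapsto\theta-\tfrac i2\log(1+2\xi_n(\theta,t))
\]
is holomorphic and $O(\e)$-close to the identity in $|\im\theta|<1/2$. It therefore has a holomorphic inverse $\Theta_n(\cdot,t)$ on the strip of half-width $1/4$. Let $\chi$ be a smooth function supported in $(-1/20,1/20)$ and equal to $1$ on $[-1/40,1/40]$. With $\zeta=\log(r/q^n)$, put
\[
\phi_n=-(Nq^2)^n\chi(\zeta)\,\re W_n\big(\Theta_n(\theta-i\zeta,t),t\big),\qquad \phi=\sum_{n\ge0}\phi_n .
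\]
The function $\phi_n$ is harmonic near $\p D_n$ and equals $-(Nq^2)^nW_n$ on $\p D_n$. Since $\log(1/q)>0.3$, the supports are disjoint and avoid the circles $r=q^{n+1/2}$. By Proposition~\ref{p:cascade}(i), \eqref{norms} and Cauchy's estimates, $\phi_n$ satisfies \eqref{psibound} with an extra factor $\rho^{Kn}$.

In the disc $r<q^{-1/2}$ define
\[
\bu=\n^\perp(\psi+\phi),\qquad \omega=\Delta\psi+\Delta\phi,\qquad \ff=\p_t\n^\perp\phi+(\Delta\phi)\,\bu^\perp .
\]
By \eqref{W}, every contour $\p D_n$ with $n\ge0$ now moves exactly with $\bu$. So the piecewise constant function $\Delta\psi$ is transported by $\bu$, and away from the origin
\[
\p_t\omega+\n\cdot(\omega\bu)=\p_t\Delta\phi+\n\cdot(\bu\Delta\phi)=\curl\ff .
\]
Thus $\p_t\bu+\omega\bu^\perp-\ff$ is curl free. Its integral along a circle $r=q^{n+1/2}$ vanishes, because there $\ff=0$, $\omega$ is constant, and the circulation does not depend on time. Hence
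\begin{equation}\label{lamb}
\p_t\bu+\omega\bu^\perp+\n H=\ff
\end{equation}
for a single-valued function $H$, which we normalize to have zero mean on $r=q^{1/2}$. With $p=H-|\bu|^2/2$, this is \eqref{euler} away from the origin.

On the support of $\Delta\phi_n$ the field $\bu$ is smooth in $x$. Since $q^{-1}\le N$, the derivatives of $\ff$ of order at most $M$ are bounded on the support of $\phi_n$ by
\[
C\rho^{Kn}N^{(M+2)n}\le CN^{-2n}\le Cr^2 .
\]
So $\ff$ extends across the origin as a $C^M$ field.

The field $\bu$ is continuous across the contours, and $N^n\sim r^{-\alpha}$ in the $n$th layer. So \eqref{psibound} gives
\[
|\bu|\le Cr^{1-\alpha},\qquad |\n\bu|\le Cr^{-\alpha},\qquad |\p_t\bu|\le Cr^{1-2\alpha}.
\]
Then \eqref{lamb} gives $|\n H|\le Cr^{1-2\alpha}$ and $|H|\le Cr^{2-2\alpha}$. Since $\alpha<3/2$, the fluxes of mass and momentum through small circles tend to zero. Therefore \eqref{euler} holds across the origin.

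It remains to localize. Multiply the stream function and $H$ by a radial cutoff that equals $1$ for $r\le q^{-1/3}$ and vanishes near and beyond $r=q^{-1/2}$. In the intermediate annulus define $\ff$ by \eqref{lamb}. This annulus contains no contour, so $\ff$ is $C^M$ there. All the fields are functions of $x$ and of $(\nu t,N\nu t)\in(\R/2\pi\Z)^2$. This proves parts (i) and (ii) of Theorem~\ref{t:main}.

\subsection{The energy balance}
On the circle $r=q^{n+1/2}$ we have $\phi=0$, $\ff=0$ and $ru_r=-\p_\theta\tilde\psi$. The angular component of \eqref{lamb} reads
\[
\p_\theta H=-r\p_r\p_t\tilde\psi+\omega\,\p_\theta\tilde\psi
\]
with $\omega$ constant. So the inward flux of energy through this circle is
\[
-\oint Hu_r\,ds=-\int_0^{2\pi}\tilde\psi\,\p_\theta H\,d\theta=\mathcal P_n(t),
\]
the function defined in \eqref{Pn}.

We claim that $\mathcal P_n$ converges in distributions to the constant $\Pi=4\pi\Pi_\infty$. Its mean value converges to $\Pi$ by Lemma~\ref{l:cons}. By \eqref{layer} and \eqref{norms}, its Fourier coefficients satisfy
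\[
\sum_\mu|\widehat{\mathcal P}_n(\mu)|\,\langle\mu\rangle_n\le C(N\gamma)^n .
\]
For $\mu\ne0$ we have $\langle\mu\rangle_n\ge N^n|\mu'|\ge N^n/|\mu|$. So the nonzero frequencies, tested against $\eta\in C_0^\infty(\R)$, contribute at most
\[
C\gamma^n\sup_{\mu}|\mu\,\hat\eta(\mu\nu)|\to0 .
\]
This proves the claim.

Away from the origin $\bu$ and $H$ are locally Lipschitz, so the local energy balance holds there with no defect. We multiply it by $\eta\in C_0^\infty(\R^2\times\R)$ and integrate over $r>q^{n+1/2}$:
\[
\iint_{r>q^{n+1/2}}\Big(\frac{|\bu|^2}2\p_t\eta+H\bu\cdot\n\eta+\eta\,\ff\cdot\bu\Big)dx\,dt=\int\mathcal P_n(t)\,\eta(0,t)\,dt+O\big(q^{(5-3\alpha)n}\big).
\]
The integrand on the left is integrable, because $3\alpha-3<2$. Letting $n\to\infty$ gives \eqref{balance} with $\Pi>0$. Theorem~\ref{t:main} is proved.

\subsection{Remarks about the Onsager conjecture}
Under the bounds of Theorem~\ref{t:main}(ii), the energy flux through the circle of radius $r$ is $O(r^{4-3\alpha})$. So it tends to zero when $\alpha<4/3$, and the theorem identifies $4/3$ as the exact threshold for dissipation at a point. This corresponds to the degree $\lambda=2/3$ singled out in \cite{LS}. In the same way, the theorem and the conservation results of \cite{CLNS,Hu} identify $3/2$ as the threshold of integrability of the vorticity, for forces of any finite smoothness.

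Our solution dissipates energy without any defect in the transport of vorticity. For a bounded function $\Gamma\in C^1$ with bounded derivative, the identity
\[
\p_t\Gamma(\omega)+\n\cdot(\Gamma(\omega)\bu)=\Gamma'(\omega)\curl\ff
\]
holds away from the origin, where $\bu$ is Lipschitz. It extends across the origin because $\oint_{|x|=r}|\bu|\,ds\to0$. On the other hand, vanishing viscosity limits with vorticity bounded in $L^p$, $p>1$, satisfy the energy equality \cite{CLNS,LN}. Hence renormalization and the local energy inequality, even together with regularity off one point, do not characterize such limits.

Two questions are left open. At $\alpha=4/3$ we have $\rho=1$, so the waves keep the same relative size on all contours and the truncation error no longer decays. Also, for a fixed wavenumber $m$ our expansion stops at a finite order $K$, which is why the force is not $C^\infty$. Both obstacles would disappear if the contour equations \eqref{W} could be solved exactly, which is a small divisor problem for infinitely many patches. We expect that the formal cascade found here corresponds to such a solution, with no force near the origin and with vorticity in $L^{3/2,\infty}$.

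\end{document}
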